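\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Pf}{\noindent{\bf Proof: }}
\newcommand{\Rmk}{\noindent{\bf Remark: }}
\newcommand{\Case}[1]{\medskip\noindent{\bf Case #1:}}

\begin{document}
\title{Finite Dehn fillings at distance three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the manifolds that attain the bounds in the finite filling
theorem of Boyer and Zhang. A one-cusped orientable hyperbolic $3$-manifold
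has two finite fillings at distance three if and only if it is the
figure-eight sister $m003$ or the census manifold $m011$. It follows that
these are the only two such manifolds with five finite fillings. The proof
recovers the canonical curve of characters from the jumping points of the
Culler--Shalen norm, and then recovers the volume from the curve.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a compact orientable $3$-manifold, bounded by a torus, whose
interior is hyperbolic of finite volume. A slope $\alpha$ on $\partial M$ is
\emph{finite} if the Dehn filling $M(\alpha)$ has finite fundamental group.
Gordon conjectured that there are at most five finite slopes and that their
mutual distances are at most three (see \cite[Problem 1.77]{Ki}). Boyer and
Zhang proved this in \cite{BZ3}, building on \cite{CGLS} and \cite{BZ1}.
Weeks \cite{W} had observed that the figure-eight sister attains both bounds.

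Their theorem leaves open which manifolds attain the bounds. The corresponding
question was answered for toroidal fillings by Gordon \cite{G}, and for the
total number of exceptional fillings in \cite{GHMTY}. For finite fillings, the
results we know of are partial. If two finite slopes are at distance three,
then neither is cyclic \cite{BZ1}, and $M$ is not the exterior of a knot in
$S^3$, by the work of Ni and Zhang \cite{NZ} using Heegaard Floer homology.
There are also complete lists of exceptional fillings for manifolds obtained
from the magic manifold \cite{MP} and for manifolds with at most nine ideal
tetrahedra \cite{D2}. Here we answer the question for all $M$. Exactly two
manifolds attain either bound, namely $m003$ and $m011$.

The starting point is Mattman's calculation \cite{Ma} of the Culler--Shalen
seminorms of the $(-2,3,n)$ pretzel knots. He locates the \emph{jumping
points} of a Seifert slope, where its trace function vanishes to excess order.
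They are characters of the base orbifold, they are simple points of the
character variety, and the excess is known exactly (see also \cite{BZ1,BB}).
Several such counts together determine the norm. We apply this idea to an
unknown manifold, and we keep track of the values of the trace functions at
the jumping points as well as their number. This pins down the canonical curve
itself. The curve determines the volume of $M$, which turns out to be small
enough for the classifications of \cite{CM} and \cite{GMM} to apply.

Other ingredients are borrowed too. Ratios of peripheral trace functions were
used by Dunfield \cite{D1}, and constraints on the Newton polygon of the
$A$-polynomial are central to \cite{BZ3}. The exactness of the volume form,
and the computation of volumes from plane curves, come from \cite{CCGLS} and
\cite{Bo}; see also \cite{GM}. Our coordinates are close to the Ptolemy
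coordinates of \cite{HMP}.

Notation and precise statements are in Section 1, which ends with a plan of
the proof.

\section{Preliminaries, Results, and Outline}

\subsection*{Finite fillings and small volumes}

We quote two theorems. Write $v_3=1.0149\ldots$ for the volume of the regular
ideal tetrahedron.

\begin{theorem}[\cite{BZ3}]\label{thBZ}
The manifold $M$ has at most five finite slopes, and the distance between any
two of them is at most three.
\end{theorem}

\begin{theorem}[\cite{CM}, \cite{GMM,Mi}]\label{thvol}
We have $\vol(M)\ge 2v_3$, with equality only for $m003$ and the figure-eight
knot exterior $m004$. If $\vol(M)\le 2.848$, then $M$ is one of $m003$,
$m004$, $m006$, $m007$, $m009$, $m010$, $m011$, $m015$, $m016$, $m017$.
\end{theorem}

Of these ten manifolds, only $m011$ has volume between $2.7$ and $2.8$.

A non-cyclic finite subgroup of $\PSL$ is irreducible. It is either dihedral
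or \emph{polyhedral}, that is, $A_4$, $S_4$ or $A_5$. Suppose that a closed
$3$-manifold $Y$ has finite fundamental group, and that this group has a
polyhedral representation. Then $Y$ is of one of three types (see \cite{BZ1}
or \cite{BB}).
\begin{itemize}
\item[T.] There is one irreducible $\PSL$-character. Its image is $A_4$, and
$H_1(Y;\Z/2)=0$.
\item[O.] There are two irreducible characters. Their images are $S_4$ and the
dihedral group of order six, and $H_1(Y;\Z/2)=\Z/2$.
\item[I.] There are two irreducible characters, with image $A_5$ and the same
kernel. They are defined over $\Q(\sqrt5)$ and are Galois conjugate. Also
$H_1(Y;\Z/2)=0$.
\end{itemize}

\subsection*{The canonical curve}

Let $X$ be the smooth projective model of the curve of $\PSL$-characters of
$\pi_1(M)$ through the holonomy character $\chi_0$. We refer to
\cite[Chapter 1]{CGLS} and \cite{BZ2} for background. The holonomy lifts to
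$\SL$. So on a finite branched cover of $X$, each $\gamma\in\pi_1(\partial M)$
has an eigenvalue function $\xi_\gamma$, multiplicative in $\gamma$. Put
$F_\gamma=\xi_\gamma-\xi_\gamma^{-1}$. Then
$f_\gamma=F_\gamma^2=\tr^2\gamma-4$ is a function on $X$, non-constant for
$\gamma\neq0$, and its degree is the Culler--Shalen norm of $\gamma$. Orders
of vanishing are always normalized on $X$, so a function on the cover may have
fractional order.

If $\gamma$ is zero in $H_1(M;\Z/2)$, its trace does not depend on the lift to
$\SL$. In that case $\tr\gamma$ is a function on $X$, defined over any field
over which $X$ is defined.

\emph{Until Section 6, $\alpha$ and $\beta$ are finite slopes at distance
three.} Modulo $3$ they are proportional, so we may orient them so that
$\alpha=\beta+3\delta$. Then $\{\beta,\delta\}$ is a basis of
$\pi_1(\partial M)$. Set
$$\gamma_j=\beta+j\delta,\qquad w_j=F_{\gamma_j}/F_\delta,\qquad
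t=\xi_\delta+\xi_\delta^{-1}.$$
These satisfy
\begin{equation}\label{eqrec}
w_{j-1}+w_{j+1}=t\,w_j,\qquad w_{j-1}w_{j+1}=w_j^2-1 .
\end{equation}
We will work with three functions on $X$:
$$a=w_1^2,\qquad b=w_2^2,\qquad z=\frac{w_1w_2}{t}=\frac{ab}{a+b-1}.$$
The last equality, and the following ones, are consequences of \eqref{eqrec}:
\begin{equation}\label{eqab}
a-1=w_0w_2,\quad b-1=w_1w_3,\quad t\,w_1w_2=a+b-1,\quad z-1=\frac{w_0w_3}{t}.
\end{equation}
The functions $a$ and $b$ determine $f_\delta$, $f_{\gamma_1}$ and
$f_{\gamma_2}$, hence the restriction of a character to $\partial M$. This
restriction is birational on $X$ by \cite[Theorem 3.1]{D1}. Thus
$\C(X)=\C(a,b)$.

A point of $X$ at which $t$ is finite is \emph{$\alpha$-jumping} if $w_3$
vanishes there, and \emph{$\beta$-jumping} if $w_0$ does. By \eqref{eqrec},
$(a,b)=(t^2,1)$ at an $\alpha$-jumping point and $(a,b)=(1,t^2)$ at a
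$\beta$-jumping point. Interchanging $\alpha$ and $\beta$ interchanges $a$ and
$b$, and we use this symmetry freely.

Finally, put $\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f$. This form is
antisymmetric and bimultiplicative. The Bloch--Wigner dilogarithm $D$ is
continuous on the Riemann sphere and satisfies $dD(q)=\eta(q,1-q)$ and
$$D(\bar q)=D(1-q)=-D(q),\qquad D(q^2)=2D(q)+2D(-q).$$
On the upper half plane $0<D\le v_3$, with equality only at $e^{\pi i/3}$.

\subsection*{Results and outline}

The first proposition describes the divisors of $a-1$ and $z-1$.

\begin{prop}\label{prjump}
The following statements hold, as do their images under the symmetry.
\begin{enumerate}
\item An $\alpha$-jumping point is a smooth point of the character variety of
$M$. It is the character of an irreducible representation $\rho$ of
$\pi_1(M(\alpha))$ with $\rho(\delta)\ne1$. Either $\rho$ is polyhedral and
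$\ord w_3=1$, or $\rho$ is dihedral, $\rho(\delta)$ lies outside the rotation
subgroup, and $\ord w_3=1/2$. If $t=0$ at the point, then $\ord t\ge\ord w_3$.
\item The function $a$ is non-constant. At a pole of $b$, it has a zero or a
pole. At a point where $a=1$,
$$\ord(a-1)=\ord w_0+\tfrac12\ord b ,$$
and $\ord w_0=0$ unless the point is $\beta$-jumping or is a pole of $t$. In
the latter case $\ord w_0=\ord t$.
\item The function $z$ is non-constant. Where $z\ne0,\infty$, the functions
$t$ and $w_j$ are finite. The zeros of $z-1$ are the jumping points with
$t\neq0$. In particular there is at least one such point.
\item The curve $X$ is defined over $\R$. It is defined over $\Q$ if some
jumping point has image $A_4$ or $S_4$, or if two $\alpha$-jumping points have
image $A_5$.
\end{enumerate}
\end{prop}

The second expresses the volume in terms of $a$ and $b$.

\begin{prop}\label{prvol}
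There is a continuous function $U\colon X\to\R$ with $U(\bar x)=-U(x)$ and
$dU=\eta(a,b)$ away from the zeros and poles of $a$ and $b$. At every point of
$X$, the function $a^{\ord b}/b^{\ord a}$ has modulus one. There is a non-real
number $\zeta$ such that $a(\chi_0)=\zeta^2$, $b(\chi_0)=(1-\zeta)^2$ and
\begin{equation}\label{eqvol}
\vol(M)=\bigl|\,2D(\zeta)-\tfrac12U(\chi_0)\,\bigr|.
\end{equation}
\end{prop}

Replacing $\chi_0$ by its complex conjugate if necessary, we take
$\operatorname{Im}\zeta>0$.

The kernel of $H_1(\partial M;\Z/2)\to H_1(M;\Z/2)$ has order two. So exactly
one of $\alpha$, $\beta$, $\delta$ is zero in $H_1(M;\Z/2)$, and up to
symmetry there are two possibilities.

\begin{prop}\label{prdelta}
If $\delta$ is zero in $H_1(M;\Z/2)$, then $M$ is $m003$.
\end{prop}

\begin{prop}\label{pralpha}
If $\alpha$ is zero in $H_1(M;\Z/2)$, then $M$ is $m011$.
\end{prop}

Together they give our Main Theorem.

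\begin{theorem}\label{thmain}
A compact orientable $3$-manifold with torus boundary and hyperbolic interior
has two finite slopes at distance three if and only if it is $m003$ or $m011$.
\end{theorem}

\begin{cor}\label{corfive}
The manifolds $m003$ and $m011$ have five finite slopes each. Every other $M$
has at most four, and their mutual distances are at most two.
\end{cor}

The four propositions are proved in order in Sections 2--5. Section 6
completes the proof of the Main Theorem, and Section 7 draws the consequences.

\section{Proof of Proposition~\ref{prjump}}

We first sort the points of $X$ into three kinds, and then examine the
representations at jumping points.

\begin{lemma}\label{lebdy}
Neither $\alpha$ nor $\beta$ is a boundary slope.
\end{lemma}

\Pf Since $M$ has a finite filling, $b_1(M)=1$. Suppose $\alpha$ is a boundary
slope. By \cite[Theorem 2.0.3]{CGLS}, one of four things happens: $M(\alpha)$
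is Haken; it is a connected sum of two non-trivial lens spaces; $M$ contains a
closed surface that stays incompressible in every filling at distance greater
than one from $\alpha$; or $M$ fibres with planar fibre of slope $\alpha$. The
third makes $\pi_1(M(\beta))$ infinite, and the others make $\pi_1(M(\alpha))$
infinite. \qed

\begin{lemma}\label{lekinds}
Every point of $X$ is of one of the following kinds.
\begin{enumerate}
\item[(i)] The function $t$ has a pole of order $W>0$. There is then a rational
number $s\ne0,3$ such that $\ord w_j=W(1-|s-j|)$ for $j\ne s$, and
$\ord w_j\ge W$ for $j=s$.
\item[(ii)] The function $t$ is finite and all the $w_j$ have poles.
\item[(iii)] The functions $t$ and $w_j$ are all finite.
\end{enumerate}
\end{lemma}

\Pf If $t$ has a pole, then $\gamma\mapsto\ord\xi_\gamma$ is a homomorphism
with $|\ord\xi_\delta|=W$. Its kernel is a slope $\beta+s\delta$, which is a
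boundary slope by Culler--Shalen theory. Lemma~\ref{lebdy} gives $s\neq0,3$.
The formulas follow from $|\ord\xi_{\gamma_j}|=W|s-j|$.

Suppose that $t$ is finite and $w_j$ has a pole. By \eqref{eqrec}, the ratios
$w_{j\pm1}/w_j$ are the roots of $q^2-tq+1-w_j^{-2}$. They are therefore
finite and non-zero, and all the $w_j$ have poles. \qed

\medskip

\noindent{\bf Proof of (1):} At an $\alpha$-jumping point $x$ we have
$\ord f_\alpha>\ord f_\delta\ge0$. If $x$ were an ideal point,
\cite[Proposition 1.6.1]{CGLS} and Lemma~\ref{lebdy} would give a closed
incompressible surface in $M(\alpha)$. So $x$ is not ideal. By
\cite[Proposition 1.5.2]{CGLS}, it is the character of a representation $\rho$
with $\rho(\alpha)=1$ and non-cyclic image. The image is finite, so $\rho$ is
irreducible.

Let $S$ be an analytic slice through $\rho$ in the representation variety. Its
tangent space is $H^1(M;\Ad\rho)$. Near $x$, the character variety is the
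quotient of $S$ by the centralizer of $\rho$. Since
$H^1(M(\alpha);\Ad\rho)=0$, the map $\rho'\mapsto\rho'(\alpha)$ embeds the
germ $S$ in $\PSL$.

Suppose $\rho(\delta)=1$, and parametrize a branch of $S$ over $x$ by
$\epsilon$. Then $\rho_\epsilon(\alpha)=\exp(\epsilon^nA(\epsilon))$ with
$A(0)\ne0$, where $n$ is the least order of a coordinate of $S$ along the
branch. So $\rho_\epsilon(\delta)=1+O(\epsilon^n)$. As it commutes with
$\rho_\epsilon(\alpha)$, it equals $\exp(c(\epsilon)\epsilon^nA(\epsilon))$
with $c$ holomorphic. This gives $\ord f_\delta\ge\ord f_\alpha$, a
contradiction.

Thus $\rho(\delta)$ is a non-trivial semisimple element. The value of any
cocycle on $\alpha$ is fixed by $\Ad\rho(\delta)$, so it lies on a line. Hence
$S$ is a smooth curve on which $F_\alpha$ is a local parameter, and $x$ is a
smooth point of the character variety. If $t(x)=0$, then $t$ is a holomorphic
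function on $S$ vanishing at $\rho$, so $\ord t\ge\ord F_\alpha=\ord w_3$. If
$\rho$ is polyhedral, its centralizer is trivial and $\ord w_3=1$.

Suppose $\rho$ is dihedral. Assume that its image normalizes a maximal torus
$T$ containing $\rho(\delta)$. The local system $\operatorname{Lie}T$ is then
trivial on $\partial M$, so $H^1(M;\operatorname{Lie}T)\ne0$ by duality.
Multiplying $\rho$ by exponentials of cocycles deforms it inside the
normalizer of $T$. Since $S$ is a smooth curve, every character of $X$ would
be of this form, which is false for $\chi_0$. So $\rho(\delta)$ is not a
rotation, and the image is not the Klein four-group. The centralizer of $\rho$
has order two and exchanges the fixed points of $\rho(\delta)$. It therefore
sends $F_\alpha$ to $-F_\alpha$, and $\ord w_3=1/2$. \qed

\medskip

\noindent{\bf Proof of (2):} By Lemma~\ref{lekinds}, a point with $\ord a=0$
is either of kind (iii), or of kind (i) with $s=2$. In both cases $b$ is
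finite. In the second, $\ord w_0=-W=\ord t$. The formula for $\ord(a-1)$ is
\eqref{eqab}. If $a$ were constant, then every point would be of one of these
two sorts, and $f_{\gamma_2}$ would have no poles. \qed

\medskip

\noindent{\bf Proof of (3):} At a point of kind (i), $z$ has a zero if $0<s<3$
and a pole otherwise. At a point of kind (ii) it has a pole. Points of kind
(i) exist, so $z$ is non-constant.

At a point of kind (iii), $z-1=w_0w_3/t$ can vanish only if the point is
jumping, and it does vanish at a jumping point with $t\ne0$. At an
$\alpha$-jumping point with $t=0$ we have $w_0=-w_2\ne0$ and
$\ord t\ge\ord w_3$, so $z\neq1$. The same holds for $\beta$. \qed

\medskip

\noindent{\bf Proof of (4):} A jumping point lies on only one component of the
character variety. So an automorphism of $\C$ that takes a jumping point to a
jumping point preserves $X$. Characters with finite image are real, and there
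is a jumping point by (3). The statement about $\Q$ follows from the
description of types T, O and I. \qed

\medskip

\Rmk If $\rho(\delta)$ has order three at a jumping point, that is, if
$t=\pm1$, then $\rho$ kills both $\alpha$ and $\beta$. The point is then
jumping for both slopes.

\section{Proof of Proposition~\ref{prvol}}

Put $m_j=\xi_{\gamma_j}^2$. The volume of a representation defines a function
$\Vol$ on the non-ideal points of $X$. It satisfies $\Vol(\chi_0)=\pm\vol(M)$,
$\Vol(\bar x)=-\Vol(x)$, and Hodgson's formula
$$d\Vol=\tfrac12\,\eta(m_2,m_1),$$
for a suitable choice of overall sign. See \cite[Section 4.5]{CCGLS},
\cite[Section 2]{D1} and \cite{F}.

Define $\zeta_1=(1-m_1)/(m_2-m_1)$ and $\zeta_2=m_2\zeta_1$. Direct
substitution gives
$$a=\zeta_1\zeta_2,\qquad b=(1-\zeta_1)(1-\zeta_2),\qquad
m_2=\frac{\zeta_2}{\zeta_1},\qquad m_1=\frac{1-\zeta_2}{1-\zeta_1}.$$
Expanding $\eta$, we obtain
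$$\eta(m_2,m_1)+\eta(a,b)=2\,dD(\zeta_1)+2\,dD(\zeta_2).$$
The $\zeta_i$ are the roots of $q^2-(1+a-b)q+a$, so $D(\zeta_1)+D(\zeta_2)$ is
a continuous function on $X$. Therefore
$$U=2\bigl(D(\zeta_1)+D(\zeta_2)-\Vol\bigr)$$
is defined off a finite set, is odd under conjugation, and has differential
$\eta(a,b)$.

The period of $\eta(a,b)$ about a point is
$2\pi\log|a^{\ord b}/b^{\ord a}|$, evaluated at that point. It vanishes by
exactness. Then $\eta(a,b)$ has at worst logarithmic growth in a local
parameter, so $U$ extends continuously to $X$.

At $\chi_0$ we have $m_1=m_2=1$. Both $\zeta_i$ take the value
$\zeta=-\tau_1/\tau_\delta$, where $\tau_1$ and $\tau_\delta$ are the
translations of $\gamma_1$ and $\delta$ in the cusp. This number is not real,
and \eqref{eqvol} follows. \qed

\section{Proof of Proposition~\ref{prdelta}}

Here we assume that $\delta$ is zero in $H_1(M;\Z/2)$. The plan is to bound
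the degrees of $a$ and $b$, list the possible divisors, and show that in all
but the simplest case the resulting curve cannot be canonical.

Since $t$ is now a function on $X$, so are
$$v=w_1w_2=\frac{a+b-1}{t}\qquad\text{and}\qquad y=\frac{w_1}{w_2}=\frac av .$$
Writing $Y=y+1/y$, we have
\begin{equation}\label{eqvy}
a=vy,\qquad b=v/y,\qquad t=Y-1/v,\qquad \eta(a,b)=2\eta(y,v).
\end{equation}
In particular $\ord a+\ord b$ is even at every point. The substitution
$(t,v,y)\mapsto(-t,-v,-y)$ preserves everything we use about these functions.
We call it the \emph{sign change}. Also $\deg t\ge2$, because $t$ takes the
same value $\pm2$ at $\chi_0$ and at $\bar\chi_0$.

At a jumping point, $\rho(\delta)$ is killed by every homomorphism from the
image of $\rho$ to $\Z/2$. By Proposition~\ref{prjump}(1), $\rho$ is
polyhedral and $\rho(\delta)$ has order $2$, $3$ or $5$. Let
$j_\alpha,j_\beta\le2$ be the numbers of jumping points of the two slopes.

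Suppose that one of these numbers is two. Then $X$ is defined over $\Q$. Let
$H(v,y)$ be the irreducible rational Laurent polynomial that vanishes on $X$.
The inward normals of its Newton polygon are the non-zero vectors
$(\ord v,\ord y)$, and these determine the lengths of the edges. By
Proposition~\ref{prvol}, the roots of the edge polynomials have modulus one.
So we may scale $H$ to make all vertex coefficients $\pm1$.

The points with $a=1$ and $v\ne0,\infty$ are the $\beta$-jumping points with
$t\ne0$. At each of them $v=t$ and $\ord(a-1)=1$. By
Proposition~\ref{prjump}(2), the polygon has no edge with inward normal
$(-1,\pm1)$. Hence, for some integers $n$ and $n'$,
\begin{equation}\label{eqQ}
H(r,1/r)=\pm r^{n}Q_\beta(r),\qquad H(r,r)=\pm r^{n'}Q_\alpha(r).
\end{equation}
Here $Q_\beta$ is the monic polynomial whose roots are the non-zero values of
$t$ at the $\beta$-jumping points, and similarly for $Q_\alpha$. Each is one
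of
\begin{equation}\label{eqlist}
1,\qquad r\pm1,\qquad (r\pm1)^2,\qquad r^2\pm r-1 .
\end{equation}

Let $2J$ be the sum of $\ord b$ over the points where $a=1$, and let $2J'$ be
the sum of $\ord a$ over the points where $b=1$. Both $J$ and $J'$ are
integers.

\begin{lemma}\label{ledeg}
We have $\deg a=j_\beta+J$ and $\deg b=j_\alpha+J'$. If $\ord a=0<\ord b$ at a
point, then $a=1$ and $t$ is finite there. The same holds with $a$ and $b$
interchanged.
\end{lemma}

\Pf Summing Proposition~\ref{prjump}(2) over the zeros of $a-1$ gives
$\deg a\le2+\frac12\deg b$, and symmetrically $\deg b\le2+\frac12\deg a$.
Suppose that $a=1$ at a pole of $t$. At that point $\ord w_0\le-1$, so
$\ord b\ge4$, and the first inequality improves to
$\deg a\le1+\frac12\deg b$. This forces $\deg b\le10/3$, a contradiction. So
$t$ is finite wherever $a=1$, and the formulas for the degrees follow.

Now suppose that $\ord a=0<\ord b$ and $a\ne1$ at some point. Then
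$$2J+2\le\deg b=j_\alpha+J',\qquad 2J'\le\deg a=j_\beta+J.$$
Thus $J=0$ and $\deg b\le3$, and one of $j_\alpha$, $j_\beta$ equals two. The
point is the only one with $\ord a=0<\ord b$, so it is rational, and
$\ord b=2$. As $|a|=1$ there, $a=-1$. The corresponding edge polynomial of $H$
is $1+vy$, up to sign and a monomial. So the lowest coefficient of $H(r,1/r)$
is $\pm2$, contrary to \eqref{eqQ} and \eqref{eqlist}. \qed

\medskip

Call a point a \emph{corner} if both $\ord a$ and $\ord b$ are non-zero. By
Lemma~\ref{ledeg} and Proposition~\ref{prjump}(2), all poles of $a$ and $b$
lie at corners. So do $\deg a-2J'$ of the zeros of $a$ and $\deg b-2J$ of the
zeros of $b$. In particular
$$2J'\le j_\beta+J,\qquad 2J\le j_\alpha+J'.$$
Both degrees are positive. By symmetry we may take $j_\beta\ge j_\alpha$, and
$J\ge J'$ if $j_\beta=j_\alpha$. The table lists all solutions of these
inequalities. For each, it gives all ways of distributing the zeros and poles
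among corners, subject to $\ord a+\ord b$ being even. Vectors on a common ray
have been added together.

\medskip
\begin{center}
\begin{tabular}{c|c|c|l|c}
$(j_\beta,j_\alpha)$ & $(J,J')$ & $(\deg a,\deg b)$ &
$(\ord a,\ord b)$ at the corners & Case\\ \hline
$(1,1)$ & $(0,0)$ & $(1,1)$ & $\pm(1,1)$, or $\pm(1,-1)$ & 1\\
$(1,1)$ & $(1,1)$ & $(2,2)$ & $(-2,-2)$ & 2\\
$(2,0)$ & $(0,1)$ & $(2,1)$ & $(-1,1),\ (-1,-1)$ & 2\\
$(2,1)$ & $(0,0)$ & $(2,1)$ & impossible & \\
$(2,1)$ & $(0,1)$ & $(2,2)$ & impossible & \\
$(2,1)$ & $(1,1)$ & $(3,2)$ & $(1,-1),\ (-3,-1)$ & 5\\
$(2,2)$ & $(0,0)$ & $(2,2)$ & $\pm(2,2)$, or $\pm(2,-2)$ & 1\\
 & & & all four of $(\pm1,\pm1)$ & 3\\
$(2,2)$ & $(1,0)$ & $(3,2)$ & $(3,-1),\ (-3,-1)$ & 4\\
$(2,2)$ & $(1,1)$ & $(3,3)$ & $(1,1),\ (-3,-3)$ & 2\\
 & & & $(1,-1),\ (-1,1),\ (-2,-2)$ & 6\\
 & & & $(1,-3),\ (-3,1)$ & 7\\
$(2,2)$ & $(2,2)$ & $(4,4)$ & $(-4,-4)$ & 2\\
 & & & $(-1,-3),\ (-3,-1)$ & 8
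\end{tabular}
\end{center}
\medskip

In Cases 3--8 the table determines the Newton polygon of $H$. By
Lemma~\ref{ledeg}, the edges with normals $(1,-1)$ and $(1,1)$ carry the
polynomials $(1-vy)^J$ and $(1-v/y)^{J'}$. Below, $\sigma$ and $\sigma_i$ are
signs and $c$, $c'$, $c_i$ are rational numbers. We use three observations
repeatedly.

\begin{itemize}
\item[(A)] A $\beta$-jumping point with $t=0$ contributes at least one to $J$.
If $j_\beta=2$, then $t$ vanishes at both $\beta$-jumping points or at
neither. So if $j_\beta=2$ and $J\le1$, then $Q_\beta$ is $(r\pm1)^2$ or
$r^2\pm r-1$. Likewise for $\alpha$.
\item[(B)] If $Q_\beta=(r-1)^2$, then $X$ has two distinct points with
$t=v=y=1$, and both are defined over $\Q(\sqrt5)$.
\item[(C)] If $X$ contains a loop on which $y=e^{i\theta}$,
$0\le\theta\le2\pi$, then $\int\log|v|\,d\theta=0$ along it. This is the
exactness of $\eta(y,v)$.
\end{itemize}

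\Case{1} Either $a/b$ or $ab$ has no zeros or poles. It is a constant, of
modulus one by Proposition~\ref{prvol}. Then $\eta(a,b)=0$, so $U=0$ and
$\vol(M)=2D(\zeta)\le2v_3$. By Theorem~\ref{thvol}, $M$ is $m003$ or $m004$.
The latter has only one finite filling \cite{Th}, so $M$ is $m003$.

We show that none of the other cases occurs.

\Case{2} By \eqref{eqvy} and Lemma~\ref{ledeg}, poles of $t$ lie at corners.
There is none on the ray through $(-1,-1)$, and there is a simple pole at a
corner $(1,1)$ or $(-1,1)$. So $\deg t\le1$, which is false.

\Case{3} Here $H=vy+\sigma_1v+\sigma_2y+\sigma_3$. The middle coefficient of
$H(r,r)$ is even, so $Q_\alpha=(r\pm1)^2$ by (A). Then $\sigma_1=\sigma_2$ and
$\sigma_3=1$, and $H$ is reducible.

\Case{4} Here $H=1-vy+cv+\sigma v^2/y$. Thus $H(r,1/r)=cr+\sigma r^3$, which
contradicts (A).

\Case{5} Here $H=1-vY+cv+\sigma v^2/y$, and
$H(r,1/r)=\sigma r(r^2-\sigma r+\sigma c)$. By (A), $c=-\sigma$. The equation
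$H=0$ becomes $t=\sigma(b-1)$, and after a sign change $b=t+1$. Since
$y^2-ty+1=1/b$, the curve is
$$y^2-ty+\frac{t}{t+1}=0 .$$
Let $t$ increase from $0$ to the positive root of $t(t+1)=4$, and take
$\operatorname{Im}y\ge0$. The ends of this arc are real points of $X$, so $U$
vanishes at both. In its interior $b>1$ and
$\cos(\arg y)=\frac12\sqrt{t(t+1)}$, so $\arg y$ is strictly decreasing. But
$a=y^2b$, so $dU=-2\log b\;d\arg y$ has constant sign along the arc. This is a
contradiction.

\Case{6} Here $H=1-vY+cv+v^2(\sigma_1y+c'+\sigma_2/y)$, and
$$Q_\beta=r^2+\sigma_2(c'-1)r+\sigma_2(c+\sigma_1).$$
The roots of $\sigma_1y^2+c'y+\sigma_2$ have modulus one. So $|c'|\le2$, and
$c'=0$ if $\sigma_1\ne\sigma_2$. If $\sigma_1\ne\sigma_2$, then (A) gives
$c=0$, and
$$H=\bigl(1-v(y-\sigma_1)\bigr)\bigl(1-v(\sigma_1+1/y)\bigr).$$
Otherwise we may take $\sigma_1=\sigma_2=1$ after a sign change. Then (A)
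leaves $(c,c')=(0,-1)$, $(-2,2)$ or $(-2,0)$. The first two give the reducible
polynomials
$$(1-v)(1+v-vY)\qquad\text{and}\qquad
\bigl(1-v(1+y)\bigr)\bigl(1-v(1+1/y)\bigr).$$
The third gives $Y=1/v-1/(1-v)$. This decreases from $+\infty$ to $-\infty$ on
$0<v<1$, so it yields a loop with $|y|=1$ and $|v|<1$, contradicting (C).

\Case{7} Here $H=1-vY+cv+c'v^2+\sigma v^3$. By \eqref{eqQ}, the curve is
$$Y=v+1/v+\sigma Q_\beta(v).$$
After a sign change, $Q_\beta$ is $(r-1)^2$ or $r^2+r-1$.

If $Q_\beta=(r-1)^2$, then $(y-1)^2/y=(v-1)^2(\sigma+1/v)$. For $\sigma=-1$
the plane curve has a cusp at $v=y=1$, with only one point of $X$ over it. For
$\sigma=1$, the function $(y-1)/(v-1)$ takes the values $\pm\sqrt2$ at the
points over $v=y=1$. Both contradict (B).

Let $Q_\beta=r^2+r-1$. If $\sigma=1$, then $Y=v^2+2v-1+1/v$. This decreases
from $+\infty$ to $-3$ on $v\le-1$, which gives a loop with $|y|=1$ and
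$|v|>1$, contradicting (C).

If $\sigma=-1$, then $Y=Y(v)=1-v^2+1/v$, which decreases from $+\infty$ to
$-\infty$ on $v>0$. Let $v_\theta>0$ solve $Y=2\cos\theta$. We claim that
$v_\theta v_{\pi-\theta}>1$ for all $\theta$, which contradicts (C). This is
clear unless one factor, say $v_\theta$, is less than one. Since $Y(2/3)>2$,
we have $v_\theta>2/3$, so $q=v_\theta+1/v_\theta$ lies between $2$ and
$13/6$. Then
$$Y(v_\theta)+Y(1/v_\theta)=4+q-q^2>0 .$$
So $Y(1/v_\theta)>Y(v_{\pi-\theta})$, and $1/v_\theta<v_{\pi-\theta}$ as
claimed.

\Case{8} Here
$$H=(vY-1)^2+cv+v^2(c_1y+c_2+c_3/y)+\sigma v^3,$$
and $H(r,1/r)=r^4+(c_3+\sigma)r^3+c_2r^2+(c+c_1)r$. As $\deg Q_\beta\le2$, we
have $c_1=-c$. Symmetrically $c_3=-c$. Put $Q(r)=r^2+(\sigma-c)r+c_2$, so that
$H(r,1/r)=H(r,r)=r^2Q(r)$. The equation $H=0$ becomes
$$v=t-\sigma Q(t),\qquad\text{with}\qquad Y=t+1/v .$$
Some jumping point has $t\ne0$, by Proposition~\ref{prjump}(3). So after a
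sign change $Q$ is $(r-1)^2$ or $r^2+r-1$.

If $Q=(r-1)^2$, then $(y-1)^2/y$ equals $(t-1)^3/v$ or $(t-1)^2(3-t)/v$. These
contradict (B) just as in Case 7.

Let $Q=r^2+r-1$. At $\chi_0$ we have $t=\pm2$, and $y$ is not real because
$\zeta=(1+a-b)/2$ is not. So $|Y|<2$ there. If $v=t^2+2t-1$, then $t=2$ and
$t=-2$ give $Y=15/7$ and $Y=-3$, so this is impossible.

There remains $v=1-t^2$. As $t=-2$ gives $Y=-7/3$, at $\chi_0$ we must have
$t=2$, $v=-3$ and $y=e^{i\theta_0}$ with $\cos\theta_0=5/6$. Since
$\zeta=\frac12-3i\sin\theta_0$ lies in the upper half plane,
$-0.6<\theta_0<0$. Now let $t$ increase from $2$. Then $Y$ increases, and it
reaches $2$ at a real point of $X$ with $t<3$. Along the way $y=e^{i\theta}$
and $3\le|v|<8$. Therefore
$$0<\tfrac12U(\chi_0)=\int_{\theta_0}^0\log|v|\,d\theta<0.6\log8<2v_3 .$$
Since $0<2D(\zeta)\le2v_3$, formula \eqref{eqvol} gives $\vol(M)<2v_3$,
contrary to Theorem~\ref{thvol}.

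This proves Proposition~\ref{prdelta}. \qed

\section{Proof of Proposition~\ref{pralpha}}

Here we assume that $\alpha$, and hence $\gamma_1$, is zero in $H_1(M;\Z/2)$.
The filling $M(\alpha)$ may now be a prism manifold, and then it can have
arbitrarily many jumping points. We get around this by using $z$, whose degree
counts only the jumping points with $t\ne0$.

Since $\tr\gamma_1=w_2-w_0$, the square root
$$u=w_2=\frac{1-a+b}{\tr\gamma_1}$$
of $b$ is a function on $X$. It is defined over $\Q$ if $X$ is.

\begin{lemma}\label{letypes}
Every $\beta$-jumping point is polyhedral. If $t\ne0$ there, its image is
$A_5$ and $\rho(\delta)$ has order five. At an $\alpha$-jumping point with
$t\ne0$, the image is $S_4$ and $t^2=2$.
\end{lemma}

\Pf In $H_1(M;\Z/2)$ we have $\delta=\beta\ne0$. So at a $\beta$-jumping
point, $\rho(\delta)$ is killed by every homomorphism from the image to
$\Z/2$. By Proposition~\ref{prjump}(1), $\rho$ is polyhedral, and
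$\rho(\delta)$ does not have order four.

The rank of $H_1(M(\alpha);\Z/2)$ exceeds that of $H_1(M(\beta);\Z/2)$ by one.
So $M(\alpha)$ is not of type T or I, and the two fillings are not both of
type O. A jumping point where $\rho(\delta)$ has order three would be a
polyhedral character of both fillings, so there is none. The lemma follows.
\qed

\medskip

If both $A_5$ characters of $M(\beta)$ are $\beta$-jumping with $t\ne0$, then
$X$ is defined over $\Q$. In that case the values of $u=\pm t$ at these two
points are the roots of $r^2+\epsilon r-1$, for some $\epsilon=\pm1$.

\begin{lemma}\label{leprism}
Some $\alpha$-jumping point has $t\ne0$.
\end{lemma}

\Pf Suppose not. By Proposition~\ref{prjump} and Lemma~\ref{letypes},
$M(\beta)$ is of type I and $t\ne0$ at every $\beta$-jumping point. These
points are the zeros of $z-1$, and they are simple zeros. So $\deg z$ is $1$
or $2$.

We claim that $u$ and $u^2-z=u\,w_3/t$ are finite and non-zero wherever $z$
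is. At such a point, $t$ and the $w_j$ are finite. If $u=0$, then $t=0$
because $z\ne0$, so $w_0=tw_1-w_2=0$. This would be a $\beta$-jumping point
with $t=0$. If $w_3/t$ had a pole, then $w_0=t=0$ again, because
$z-1=w_0w_3/t$ is finite. Finally, $w_3/t$ has no zero, because $t=0$ and
$\ord t\ge\ord w_3$ at every $\alpha$-jumping point. This proves the claim.

If $\deg z=1$, then $u$ and $u^2-z$ are both monomials in $z$. This forces
$u^2$ to be a constant multiple of $z$, which is impossible. So $\deg z=2$.

The norms of $u$ and $u^2-z$ to $\C(z)$ are monomials, and the trace $\tau$ of
$u$ is a Laurent polynomial. Evaluating at $z=1$, we see that the norm of $u$
is $-z^n$ for some $n$, and that $\tau(1)=\pm1$. The norm of $u^2-z$ is then
$(z^n-z)^2-z\tau^2$, whose value at $z=1$ is $-1$. So for some $h$,
$$z\tau^2=(z^n-z)^2+z^h .$$
The highest and lowest exponents on the left are both odd. If $n\ne1$, the
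highest or the lowest exponent on the right is $2$ or $2n$. Hence $n=1$ and
$\tau=\pm z^m$ for some $m$, and $u^2-z=\tau u$.

Put $k=w_1/w_3=z/(u^2-z)$ and $p=1-2m$. Then
$$k(k+1)=z^p,\qquad b=z(k+1)/k,\qquad a=k(b-1).$$
It follows that
$$\eta(a,b)=\eta(k,z)+\eta(k,k+1)-dD(b)=(1+1/p)\,dD(-k)-dD(b).$$
Comparing values at a real point of $X$, we get $U=(1+1/p)D(-k)-D(b)$. At
$\chi_0$ we have $-k=\zeta/(2-\zeta)$, and
$D(b)=D((1-\zeta)^2)=-2D(\zeta)+2D(\zeta-1)$. So \eqref{eqvol} reads
$$\vol(M)=\Bigl|\,D(\zeta)+D(\zeta-1)
-\tfrac12\bigl(1+\tfrac1p\bigr)D\Bigl(\frac{\zeta}{2-\zeta}\Bigr)\Bigr| .$$
All three arguments lie in the upper half plane, and
$0\le\frac12(1+\frac1p)\le1$. Moreover $\zeta$ and $\zeta-1$ are not both
equal to $e^{\pi i/3}$. Thus $\vol(M)<2v_3$, contrary to
Theorem~\ref{thvol}. \qed

\medskip

So $M(\alpha)$ is of type O, its $S_4$ character is $\alpha$-jumping with
$(a,b)=(2,1)$, and $X$ is defined over $\Q$. There is at most one other
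$\alpha$-jumping point. It is dihedral, with $t=0$.

\begin{lemma}\label{leu}
The function $u$ has degree one. After replacing $u$ by $-u$ if necessary, $a$
is one of
$$1+u,\qquad u(u+1),\qquad \frac{u+1}{u^2}.$$
\end{lemma}

\Pf Parts (1) and (2) of Proposition~\ref{prjump} give
$$\deg a\le2+\tfrac12\deg b,\qquad \deg b\le\tfrac32+\tfrac12\deg a .$$
So $\deg b\le10/3$. As $\deg b=2\deg u$, we have $\deg u=1$ and $\deg a\le3$.

Away from $u=0,\infty$, the function $a$ has no poles, and the zeros of $a-1$
are the $\beta$-jumping points with $t\neq0$. These zeros are simple. Since
$X$ is defined over $\Q$, there are two of them or none. Hence
$$a=1+c\,u^mQ(u),\qquad Q=1\ \text{ or }\ Q=u^2+\epsilon u-1 .$$
Choose the sign of $u$ so that the $S_4$ character is at $u=1$. Then $a(1)=2$.
At $u=-1$ we also have $b=1$. This point is not $\alpha$-jumping with
$t\ne0$, so Proposition~\ref{prjump}(2) gives $a(-1)=0$. By the same
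proposition, $a(\infty)$ is $0$ or $\infty$.

If $Q=1$, these conditions say that $a=1+u^m$ with $m$ odd and positive. At
$u=0$ we have $m=\ord w_0+1\le2$. So $a=1+u$.

Otherwise they say that $c=\epsilon$ and $m$ is even, and $\deg a\le3$ gives
$m=0$ or $m=-2$. For $m=-2$, the condition at $u=\infty$ gives $\epsilon=-1$
and $a=(u+1)/u^2$. For $m=0$, we get $a=u(u+1)$ or $a=-(u+1)(u-2)$. In the
last case $a$ has a simple zero at $u=2$, where $|b|\ne1$. This contradicts
Proposition~\ref{prvol}. \qed

\medskip

At $\chi_0$ we have $a=\zeta^2$ and $u=\pm(1-\zeta)$. If $a=1+u$, this gives
$\zeta\in\{-2,0,1\}$. If $a=u(u+1)$, it gives $\zeta\in\{0,2/3\}$. As $\zeta$
is not real, we conclude that
$$a=\frac{u+1}{u^2},\qquad b=u^2 .$$
Then $\eta(a,b)=2\eta(u+1,u)=-2\,dD(-u)$, so $U=-2D(-u)$ and
$$\vol(M)=|\,2D(\zeta)+D(-u(\chi_0))\,| .$$
If $u(\chi_0)=\zeta-1$, this equals $D(\zeta)$, which is too small. So
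$u(\chi_0)=1-\zeta$, and
$$\zeta^4-2\zeta^3+\zeta^2+\zeta-2=0 .$$
This quartic has two real roots. Its root in the upper half plane is
$\zeta\approx0.7066+1.0014\,i$, and
$$\vol(M)=2D(\zeta)+D(\zeta-1)\approx2(0.9918)+0.7983\approx2.782 .$$
By Theorem~\ref{thvol}, $M$ is $m011$. This proves
Proposition~\ref{pralpha}. \qed

\section{Proof of Main Theorem}

Suppose $M$ has finite slopes $\alpha$ and $\beta$ at distance three. One of
$\alpha$, $\beta$, $\delta$ is zero in $H_1(M;\Z/2)$. So $M$ is $m003$ or
$m011$, by Propositions~\ref{prdelta} and \ref{pralpha}.

For the converse, let $N$ be the magic manifold, with the slope conventions of
Martelli and Petronio. By \cite[Theorems 1.2 and 1.3]{MP}, the manifolds
$N(-4,-3/2)$ and $N(-5,-3/2)$ are hyperbolic and have the following fillings.
A triple denotes a Seifert manifold over the sphere with those indices.
$$
\begin{array}{c|ccccc}
 & \infty & -3 & -2 & -1 & 0\\ \hline
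N(-4,-3/2) & \text{lens} & (2,3,3) & \text{lens} & \text{lens} & (2,3,3)\\
N(-5,-3/2) & \text{lens} & (2,3,4) & \text{lens} & (2,2,3) & (2,3,5)
\end{array}
$$
All ten fillings are finite, and $\Delta(-3,0)=3$. By Theorem~\ref{thBZ},
neither manifold has any other finite filling, so the two manifolds are
different. By the first part of the proof, they are $m003$ and $m011$. The
first is Weeks' example $m003$, since its fillings at distance three have odd
first homology and Proposition~\ref{prdelta} applies. \qed

\section{Applications}

\noindent{\bf Proof of Corollary~\ref{corfive}:} The table in Section 6 gives
the first statement. For any other $M$, Theorems~\ref{thBZ} and \ref{thmain}
show that distinct finite slopes are at distance one or two. They therefore
have distinct images in the projective line over $\Z/3$, which has four
points. \qed

\medskip

The same table also shows which spherical manifolds can occur.

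\begin{cor}
Up to homeomorphism and order, there are exactly two triples
$(M,\alpha,\beta)$ with $\alpha$ and $\beta$ finite slopes at distance three.
In one, both fillings are of type T. In the other, they are of types O and I.
In particular, a lens space or prism manifold filling is at distance at most
two from every finite filling.
\end{cor}

Neither $m003$ nor $m011$ is the exterior of a knot in $S^3$. So
Theorem~\ref{thmain} contains the distance bound of Ni and Zhang \cite{NZ},
with a proof that does not use Floer homology.

\medskip

\Rmk Dunfield \cite{D2} conjectures that only four manifolds, one of which is
$m011$, have three finite non-abelian fillings. By Theorem~\ref{thmain}, in
any example other than $m011$ these fillings are at mutual distance at most
two. Our method does not classify pairs of finite slopes at distance two, and
so does not settle that conjecture.

\end{document}
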